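\documentclass{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\II}{\mathbf{I}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\save}{save}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\rk}{rk}

\title{Better Exact Hopsets for Unweighted Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An \emph{exact hopset} is a set of weighted edges whose addition to a graph changes no distance, but gives every reachable pair a shortest path with few edges.
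Folklore sampling reaches about $\sqrt n$ hops with $O(n)$ new edges.
Bodwin and Hoppenworth (FOCS 2023) proved that this is nearly optimal for weighted graphs, and asked whether the same is true for unweighted graphs.
We show that it is not.
For an absolute constant $\delta>0$, every $n$-node unweighted graph, directed or undirected, has an exact hopset with $O(n^{1-\delta})$ edges and hopbound $O(n^{1/2-\delta})$.

The main step finds a single new edge that shortens unexpectedly many paths in a given family of shortest paths.
It builds on the pigeonhole argument that Bodwin and Vassilevska Williams introduced for distance preservers, which we amplify over logarithmically many scales by an entropy argument.
\end{abstract}

\section{Introduction}

How many edges must be added to a graph before all of its distances can be realized in a small number of steps?
A set of edges added for this purpose is called a \emph{hopset} \cite{Coh00}.
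Hopsets are a standard tool in parallel, distributed and dynamic shortest path algorithms, whose cost often depends on the number of edges along a path.
We discuss two versions of the question: what one new edge can achieve, and what $O(n)$ new edges can achieve together.

\subsection{Popular Shortcuts}

\begin{definition}[Savings and Intervals]
For a shortest path $\pi=(z_0,\dots,z_L)$, let $\save_\pi(z_a,z_b):=b-a-1$ when $a<b$, and let $\save_\pi(u,v):=0$ for all other node pairs.
The \emph{interval} $\Int(u,v)$ is the set of nodes that lie on some shortest $u\leadsto v$ path.
\end{definition}

In an $n$-node graph, a random node pair saves $\Omega(L^3/n^2)$ hops on $\pi$ in expectation.
At $n=L^2$ this is $\Omega(1/L)$.
Bodwin and Hoppenworth \cite{BH23} built weighted graphs on $\widetilde\Theta(L^2)$ nodes, with a family of unique shortest paths, in which no pair has average savings above $\widetilde O(1/L)$.
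Our first result rules out such families when the weights are small integers.

\begin{theorem}\label{thm:popular}
There is a constant $\eps\in(0,1)$ such that the following holds for every sufficiently large power of two $L$.
Let $G$ be a directed graph with positive integer weights on $n\le L^{2+\eps}$ nodes.
Let $\pi=(z_0,\dots,z_L)$ be drawn from any distribution on shortest paths with exactly $L$ edges.
Suppose that $z_0$ takes at most $L^{1+\eps}$ values, and that $\dist(z_0,z_L)$ and $|\Int(z_0,z_L)|$ never exceed $L^{1+\eps}$.
Then some nodes $u,v$ satisfy $\E\save_\pi(u,v)\ge L^{-1+\eps}$.
\end{theorem}

\subsection{Exact Hopsets}

\begin{definition}[Exact Hopsets]
An \emph{exact hopset} of $G$ with \emph{hopbound} $\beta$ is a set $H$ of edges $(u,v)$, each of weight $\dist_G(u,v)$, such that every reachable pair has a shortest path in $G\cup H$ with at most $\beta$ edges.
\end{definition}

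The folklore construction \cite{UY91} joins all pairs among $\sqrt n$ random nodes and has hopbound $\widetilde O(\sqrt n)$.
A greedy construction removes the logarithm \cite{BRR10,BBB25}.
With $\widetilde O(n)$ edges, the hopbound has been improved to $\widetilde O(n^{1/3})$ when only reachability \cite{KP22a} or approximate distances \cite{BW23} are required.
For exact distances in weighted graphs, there is a lower bound of $\widetilde\Omega(\sqrt n)$ \cite{BH23}.

In unweighted graphs the lower bound has risen from $n^{1/5-o(1)}$ \cite{KP22b} to $\widetilde\Omega(n^{1/4})$ \cite{BH23} to $\Omega(n^{2/7})$ \cite{HXX25}.
To our knowledge the upper bound has stayed at $O(\sqrt n)$, even for undirected graphs.
Open Question 2 of \cite{BH23} asks whether $O(n^{1/2-c})$ is possible for some $c>0$.
We prove that it is.

\begin{theorem}\label{thm:hopset}
There is a constant $\delta>0$ such that every $n$-node unweighted graph, directed or undirected, has an exact hopset with $O(n^{1-\delta})$ edges and hopbound $O(n^{1/2-\delta})$.
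The same holds for graphs with integer weights in $[1,n^\delta]$.
\end{theorem}

The hopset can be computed in polynomial time.
Our $\delta$ is very small and we do not estimate it, so the correct exponent remains open.

\begin{conjecture}
Every $n$-node unweighted graph has an exact hopset with $O(n)$ edges and hopbound at most $n^{1/3+o(1)}$.
\end{conjecture}

\paragraph{Technical Overview.}
We start from an idea of Bodwin and Vassilevska Williams \cite{BV21}.
Along a shortest path from $x$, the \emph{offset} $\dist(x,\cdot)-\dist(y,\cdot)$ to another source $y$ is a monotone integer.
If its range is small, then by the pigeonhole principle it is constant on long subpaths, and shortest paths from $y$ can be rerouted along these subpaths.
They used this for distance preservers, and it was developed further for that purpose in \cite{HXX25,CCTY26}.

Informally, suppose that a $D$ fraction of the paths through a node have mutual offsets that grow at rate $e$ per step.
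These paths can share subpaths of length $1/e$, and Theorem \ref{thm:popular} follows if $e$ is polynomially smaller than $D$.
Grouping paths with nearby sources only gives $e\approx D$.
For lines in the Euclidean plane, however, an angle of $D$ gives $e\approx D^2$.

We show that a graph on about $L^2$ nodes is too small to avoid this planar behavior.
We partition the graph into finer and finer cells, and in each cell we form the matrix of offset rates, indexed by sources and paths.
Rank four or more forces fast growth, which cannot occur at all scales.
Rank at most three, together with nonnegative entries and a zero diagonal, lets us split the paths into $1/r$ classes with rates about $r^2$.
This gains a constant factor, and we can collect such a factor $\Omega(\log L)$ times.

Several other ingredients are borrowed.
The rank dichotomy resembles the broad/narrow analysis of Bourgain and Guth \cite{BG11}.
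Our growth bound is an entropy form of Guth's proof \cite{Gut15} of the multilinear Kakeya inequality \cite{BCT06}.
We also use coarse differentiation \cite{EFW12}, Minty's parametrization \cite{Min62}, and maximum-volume submatrices \cite{GT01}.
The random partitions are similar in spirit to the pivots of \cite{Fin18,JLS19}.
Apart from standard facts about entropy, everything we need is proved below.

\section{Popular Shortcuts}

This section proves Theorem \ref{thm:popular}.
Assume for contradiction that
\begin{equation}\label{eq:hard}
\E\save_\pi(u,v)<L^{-1+\eps}\quad\text{for all nodes }u,v.
\end{equation}
We use three constants: a small $r>0$, an integer $s$ that is large in terms of $r$, and an integer $N$ that is large in terms of both.
Set
$$\Gamma:=\log(1/r),\qquad \eta:=r^{12},\qquad B:=2\Gamma+1,\qquad \eps:=1/(20N).$$
Logarithms are binary, and $o(\cdot)$ refers to $L\to\infty$ with the constants fixed.
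We write $\HH$ for entropy and $\II$ for mutual information.
If a distribution $\mathcal P$ has relative entropy at most $d$ with respect to $\mathcal Q$, then for every variable $Z>0$ and event $\mathcal E$,
\begin{align}
\E_{\mathcal P}\log Z&\le d+\log \E_{\mathcal Q}Z,\label{eq:dv}\\
\mathcal P(\mathcal E)&\le (d+1)/\log(1/\mathcal Q(\mathcal E)).\label{eq:rare}
\end{align}
The first is Jensen's inequality, and the second is its special case $Z=1+\one_{\mathcal E}/\mathcal Q(\mathcal E)$.

\subsection{Offsets}

Let $\lambda:=\lfloor L^{1+\eps}\rfloor$.
Independently of $\pi$, choose a \emph{position} $t\in\{1,\dots,L\}$ and a \emph{shift} $U\in\{1,\dots,\lambda\}$ uniformly and independently.
Write $x:=z_0$ for the \emph{source}, and put $z:=z_t$, $\Lambda:=(\pi,U)$ and $\omega:=(\Lambda,t)$.
The \emph{points} of $\Lambda$ are the pairs $p_b:=(z_b,\dist(x,z_b)+U)$, and we write $p:=p_t=(z,\tau)$.
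For each possible source $y$, define the \emph{offset} of a point and its increment at $t$ by
$$\phi_y(z,\tau):=\tau-\min\{\dist(y,z),\lambda\},\qquad g_y:=\phi_y(p_t)-\phi_y(p_{t-1}).$$
By the triangle inequality, $g_y$ is a nonnegative integer.
The increments along a path sum to at most $2\lambda$, so $\E g_y\le 2L^\eps$.
For the path's own source we have $g_x=0$.

\begin{lemma}\label{lem:start}
$\HH(p)\le 3.03\log L$, \ $\II(\pi,t;\tau\mid z)\le1$, \ and \ $\II(x;p)\le 5\eps\log L$.
\end{lemma}
\begin{proof}
There are at most $2\lambda$ values of $\tau$, and $\HH(\tau\mid\pi,t)=\log\lambda$.
This gives the first two bounds.
The event $\mathcal A=\{t>L^{1-\eps}+1\}$ has probability $1-o(1)$, and \eqref{eq:hard} gives $\Pr[x=u,\,z=v,\,\mathcal A]\le L^{-3+2\eps}$ for all $u,v$.
So $\HH(x,z)\ge(3-2\eps-o(1))\log L$, while $\HH(x)+\HH(z)\le(3+2\eps)\log L$.
Finally, $\II(x;p)\le\II(x;z)+1$.
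\end{proof}

\subsection{The Refinement Process}

We reveal information about $\omega$ in $K:=\lfloor0.99(\log L)/N\rfloor$ rounds.
Round $k\in\{0,\dots,K-1\}$ consists of the \emph{levels} $kN<j\le(k+1)N$.
Put $J:=KN$ and $T_j:=L/2^j$, so that $T_J\ge L^{0.01}$.

The \emph{transcript} at the start of round $k$ is $W_k$, and $W_0$ is empty.
It determines the conditional law $\nu_k$ of $x$, and a positive \emph{rate} $a_k(y)\ge\E[g_y\mid W_k]$ for each source $y$.
We start with $a_0(y):=2L^\eps$.
We drop the subscript $k$ when the round is clear, and use the norm
$$\|f\|:=\sum_y \nu(y)\,|f(y)|/a(y).$$

\begin{mdframed}
\textbf{(Round $k$)}
\begin{enumerate}
\item For each level $j$ of the round, source $y$, and integer $|b|\le2\lambda$, independently place the question ``is $\phi_y(p)\ge b$?'' in a set $Q_j$ with probability $1-2^{-\nu(y)/(a(y)T_j)}$.
Also choose a uniformly random level $j_k$ of the round.
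\item Let $Y_j$ consist of $W_k$, all choices made in step 1, and the answers to the questions of levels up to $j$.
\item Announce a \emph{class} $C_k$, as described below.
\item Set $W_{k+1}:=(Y_{(k+1)N},C_k)$ and $a_{k+1}(y):=\E[g_y\mid W_{k+1}]+r^2a_k(y)$.
\end{enumerate}
\end{mdframed}

A value of $Y_j$ is a \emph{cell}, and its \emph{center} is the vector $c_j(y):=\E[\phi_y(p)\mid Y_j]$.
Let $Y_j^-$ be $Y_j$ without the answers of level $j$, and let $h_j:=\HH(Y_j\mid Y_j^-)$.

We also track a set of positions containing $t$, called the \emph{piece}, which is not part of the transcript.
It starts as $\{1,\dots,L\}$.
At level $j$ we keep only the positions that lie in the same dyadic block of length $T_j$ as $t$ and whose points answer $Q_j$ as $p$ does.
Call the result $P_j$.
It consists of consecutive positions, because offsets are monotone.

\begin{definition}[Cores]
Suppose levels $j$ and $j+s$ are in the same round.
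For $b\in P_j$, let $Y'$ be the level-$(j+s)$ cell that the point $p_b$ would produce, and let $c'$ be its center.
Call $b$ \emph{regular} if
$$\|\phi(p_b)-c'\|\le2^{-s/2}T_j\qquad\text{and}\qquad\Pr[Y'\mid Y_j]\ge2^{-s^2}.$$
If the first and last regular positions $t^-,t^+$ satisfy $t^+-t^-\ge\max\{|P_j|/2,\,2^{-s/4}T_j\}$, then the \emph{core} of $P_j$ is $\{t^-+1,\dots,t^+\}$.
In all other cases the core is empty.
\end{definition}

The class $C_k$ equals $\bot$ if $t$ is outside the core of $P_{j_k}$.
Otherwise it is a function of $(\Lambda,Y_{j_k},P_{j_k})$, possibly also $\bot$.
It takes at most $r^{-2}$ values in each cell.
We choose this function in Section \ref{sec:flat}.
At the end of the round we cut the current piece at the two ends of that core, and keep the part containing $t$.

For fixed $\Lambda$ and fixed random choices, all positions in the current piece produce the same history.
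Hence \emph{given $\Lambda$, the current transcript and the current piece, $t$ is uniform in that piece}.
We use this fact throughout.

\begin{lemma}[Pieces Are Long]\label{lem:long}
$\E[1/|P_j|]\le15/T_j$ for all $j$, and the final piece $P$ has $\E[1/|P|]\le15/T_J$.
\end{lemma}
\begin{proof}
Each expectation is the probability that $t$ is first in its piece.
At level $j$, the position $t$ becomes first only if it starts a dyadic block or $Q_j$ separates $p_{t-1}$ from $p_t$.
This has probability at most $(1+\E\|g\|)/T_j\le2/T_j$.
So if the probability is at most $15/T_{kN}$ when round $k$ starts, it is at most $(15\cdot2^{kN-j}+4)/T_j$ at level $j$.
At the last level of the round this is at most $5/T_j$.
Cutting at the core creates at most two new first positions in $P_{j_k}$, so it at most triples the probability.
\end{proof}

\begin{lemma}[Cells Are Small]\label{lem:small}
$\E\|\phi(p)-c_j\|\le T_jh_j$.
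\end{lemma}
\begin{proof}
Given $W_k$, two fixed points $p,p'$ answer $Q_j$ identically with probability exactly $2^{-\|\phi(p)-\phi(p')\|/T_j}$.
Let $p'$ be a conditionally independent copy of $p$ given $Y_j$, and let $\mu:=\Pr[Y_j\mid Y_j^-]$.
Since $Q_j$ is independent of $p$ given the rest of $Y_j^-$, we get
$$\E\big[\mu\cdot2^{\|\phi(p)-\phi(p')\|/T_j}\big]=1.$$
By Jensen's inequality, $\E\|\phi(p)-\phi(p')\|\le T_j\,\E\log(1/\mu)=T_jh_j$.
Averaging over $p'$ inside the norm completes the proof.
\end{proof}

We keep account of information using
$$\beta_k:=\II(x;W_{k+1}\mid W_k),\qquad i_k:=\II(x;p\mid W_k),\qquad S_k:=\sum_{l<k}\HH(C_l\mid Y_{j_l}).$$

\begin{lemma}[Budgets]\label{lem:budget}
$\sum_jh_j\le3.1J$ and $\II(\omega;W_k\mid p)\le S_k$.
Moreover, $\sum_k\beta_k\le BK$ and $i_k\le BK$.
\end{lemma}
\begin{proof}
Answers are functions of $p$, so $h_j=\II(p;Y_j\mid Y_j^-)$, and these terms sum to at most $\HH(p)\le 3.1J$.
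Given $p$, only the classes carry information about $\omega$, which proves the second bound.
Lastly,
$\II(x;W_k)+i_k=\II(x;p,W_k)\le i_0+S_k\le K+2\Gamma K$.
\end{proof}

The contradiction will come from the potential
$$\Phi_k:=\E\log a_k(x)+i_k+S_k.$$
By Lemma \ref{lem:start}, $\Phi_0\le1+6\eps\log L$.

\subsection{The Pigeonhole Bound}

We first show that the potential cannot become very negative.
This is where we use the rerouting idea of \cite{BV21}.

\begin{lemma}\label{lem:pigeon}
$\Phi_K\ge-5\eps\log L$.
\end{lemma}
\begin{proof}
In this proof, let $\omega'$ be a conditionally independent copy of $\omega$ given $(p,W_K)$, with primes marking its components.
Divide the final piece of $\omega$ into \emph{runs}, starting a new run at every position where $\phi_{x'}$ increases.
Suppose $t$ is the $\ell$th position of its run.
We bound $\E\log\ell$ from both sides.

\emph{Lower bound.}
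Let $f$ be the probability, given $W_K$, that $t$ is first in the final piece.
Replace $x'$ by a fixed source $y$.
The sum of $1/\ell$ over a run is at most $1+\log L$, and every increase of $\phi_y$ is at least $1$.
Thus
$$\E[1/\ell\mid W_K]\le(1+\log L)(a_K(y)+f).$$
Since $\II(x';\omega\mid W_K)\le i_K$, inequality \eqref{eq:dv} gives
$$\E\log\ell\ge-\E\log(a_K(x)+f)-i_K-o(\log L).$$
For $N\ge200\Gamma$ we have $a_K\ge r^{2K}\ge L^{-0.01}$.
Lemma \ref{lem:long} gives $\E f\le15L^{-0.01}$, so removing $f$ changes the right side by at most $4$.
Therefore
\begin{equation}\label{eq:runs}
\E\log\ell\ge S_K-\Phi_K-o(\log L).
\end{equation}

\emph{Upper bound.}
Let $I':=\Int(x',z'_L)$.
For $u\in I'$ with $\dist(x',u)<\dist(x',z')$, let $\rk(u)$ count the nodes $v\in I'$ with $\dist(x',u)\le\dist(x',v)<\dist(x',z')$.
Then $\sum_u1/\rk(u)\le1+\log\lambda$.
Define
$$F:=\one[z=z']\sum_u\save_\pi(u,z')/\rk(u).$$
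If $(\pi,t)$ and $(\pi',t')$ were independent, then \eqref{eq:hard} would give $\E F\le L^{-2+\eps}(1+\log\lambda)$.
Let $\mu$ be the law of $z$.
If instead they were independent given a common node $z\sim\mu$, the same sum would give $\E[n\mu(z)F]\le L^{2\eps}(1+\log\lambda)$.
The relative entropy of the true law with respect to this second one is
$$\II(\pi,t;\pi',t'\mid z)\le\II(\pi,t;\tau,W_K\mid z)\le1+S_K.$$
Also $1+F\le(1+n\mu(z)F)(1+1/(n\mu(z)))$ and $\E[1/(n\mu(z))]\le1$.
So by \eqref{eq:dv},
$$\E\log(1+F)\le S_K+(2\eps+o(1))\log L.$$

It remains to compare $F$ with $\ell$.
Put
$$b:=\max_{1\le l\le t}\frac{\dist(z_{t-l},z)}{l},\qquad
b':=1+\max_{l\ge1}\frac{|\{v\in I':0<\dist(x',z')-\dist(x',v)\le l\}|}{l}.$$
For fixed $l$, each edge of $\pi$ and each node of $I'$ is counted for at most $l$ positions.
So both ratios have mean at most $\lambda/L$, where we read $z_{t-l}$ as $z_0$ if $l>t$.
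Rounding $l$ up to a power of two shows that $\E b,\E b'=O(L^\eps\log L)$.

The offset $\phi_{x'}$ is constant on the run.
Hence $z_{t-\ell+1},\dots,z_{t-1}$ lie on a shortest $x'\leadsto z$ path, so they belong to $I'$, and each has $\rk$ at most $bb'\ell$.
It follows that
$$1+F\ge1+\frac{(\ell-1)(\ell-2)}{2bb'\ell}\ge\frac{\ell}{4bb'}.$$
So $\E\log\ell\le S_K+(4\eps+o(1))\log L$, and \eqref{eq:runs} completes the proof.
\end{proof}

\subsection{Flat Cells}\label{sec:flat}

We next describe the cells in which a class can lower the potential.
At level $j$, put $\hat a(y):=a(y)+\E[g_y\mid Y_j]$.
Let $M(y,\omega)$ be the average of $g_y/\hat a(y)$ over the positions of $P_j$.
Let $M^\circ(y,\omega)$ be the same average over the core if $t$ is in the core, and $0$ otherwise.
Then
$$M(x,\omega)=0,\qquad M^\circ\le2M,\qquad \E[M(y,\omega)\mid Y_j]\le1,\qquad \E[M^\circ(y,\omega)\mid Y_j]\le1$$
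for every fixed $y$.
From now on, $\omega'$ denotes a conditionally independent copy of $\omega$ given $Y_j$, and $x'$ is its source.

\begin{definition}[Flat Cells]
A cell is \emph{flat} if there are vectors $\xi(y),w(\omega)\in\mathbb R^3$, with $w$ depending only on $(\Lambda,P_j)$, such that conditionally on the cell we have $|\xi|\le2$, $\E|w|\le3$, and:
\begin{itemize}
\item[(F1)] $\Pr[t\text{ is not in the core}]\le\eta$,
\item[(F2)] $\Pr[\,|\ip{\xi(x)}{w(\omega)}|>\eta\,]\le\eta$,
\item[(F3)] $\Pr[\,\ip{\xi(x')}{w(\omega)}<-\eta\,]\le\eta$,
\item[(F4)] $\E\big(M^\circ(x',\omega)-2|\ip{\xi(x')}{w(\omega)}|\big)_+\le\eta$.
\end{itemize}
\end{definition}

For a class $C$ in a given cell, and with everything conditioned on that cell, define
$$\varrho(y,c):=\frac{\E[g_y\mid C=c]}{\hat a(y)},\qquad
\cost(C):=\E\log\big(r^2+\varrho(x,C)\big)+\HH(C)+\HH(C\mid x).$$

\begin{lemma}\label{lem:step}
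$\Phi_{k+1}-\Phi_k\le1+\E\cost(C_k)$.
\end{lemma}
\begin{proof}
Write $Y:=Y_{j_k}$, $C:=C_k$, $d_1:=\II(x;Y\mid W_k)$ and $d_2:=\II(x;W_{k+1}\mid Y,C)$.
Let $\check a(y):=\hat a(y)(r^2+\varrho(y,C))$.
For each fixed $y$ we have $\E[\hat a(y)\mid W_k]\le2a_k(y)$ and $\E[a_{k+1}(y)\mid Y,C]\le\check a(y)$.
So \eqref{eq:dv} gives
$$\E\log\frac{\hat a(x)}{a_k(x)}\le d_1+1,\qquad\E\log\frac{a_{k+1}(x)}{\check a(x)}\le d_2.$$
Answers are functions of $p$, so the chain rule gives
$$\II(x;p\mid Y)=i_k-d_1,\qquad i_{k+1}=\II(x;p\mid Y,C)-d_2.$$
Finally, $\II(x;p\mid Y,C)\le\II(x;p\mid Y)+\HH(C\mid x,Y)$.
When we add these bounds, $d_1$ and $d_2$ cancel.
\end{proof}

\begin{lemma}[Gain in a Flat Cell]\label{lem:gain}
Every flat cell has a class $C$ with $\cost(C)\le-\Gamma/8+O(1)$.
The hidden constants here and in the proof are absolute.
\end{lemma}
\begin{proof}
Write $\xi,w$ for the vectors of $\omega$ and its source, and $\xi',w'$ for those of $\omega'$.
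Each class we consider is $\bot$ outside an event $\mathcal V$ of probability $\rho\ge1/4$, and each of its other values has probability at least $r^5$.
Since $\varrho(y,\bot)\le1/\Pr[C=\bot]$, the value $\bot$ contributes at most $O(1)$ to the first term of the cost.
Any other value $c$ occurs on a union of cores, so (F4) gives
$$\E[\varrho(x,c)\mid C=c]=\E[M^\circ(x',\omega)\mid C=C'=c]\le2\,\E\big[\,|\ip{\xi'}{w}|\ \big|\ C=C'=c\,\big]+r^2.$$
Say that $C$ has \emph{order} $e\in\{1,2\}$ if the last expectation is $O(r^e)$ for all $c\ne\bot$.
By Jensen's inequality, such a class satisfies
\begin{equation}\label{eq:order}
\cost(C)\le-e\rho\Gamma+\HH(C)+\HH(C\mid x)+O(1).
\end{equation}

Call $\omega$ \emph{usable} if $t$ is in the core, $|w|\le30$ and $|\ip\xi w|\le\eta$.
This has probability at least $0.8$.
If the usable outcomes with $|\xi|\le r$ have probability at least $1/4$, let $\mathcal V$ be this event and give $C$ a single value on it.
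This class has order $1$ and we are done.
The same applies to the usable outcomes with $|w|\le r$.

Otherwise, the usable outcomes with $|\xi|,|w|>r$ have probability at least $0.3$.
Let $\hat\xi,\hat w$ be their unit vectors, so that $|\ip{\hat\xi}{\hat w}|\le r^2$.
\emph{Label} each such outcome by the pair $(A_1,A_2)$ of grid cubes of side $r$ containing $\hat\xi$ and $\hat w$.
There are $O(r^{-4})$ labels.
Call a label \emph{heavy} if its probability is at least $r^5$, and let $\mathcal V$ be the event of having a heavy label.
Then $\rho\ge0.3-O(r)\ge1/4$.

\emph{There are only $O(1/r)$ heavy labels.}
For each one, take an outcome with that label and form the $r$-neighborhood of the parallelogram $\{\alpha\hat\xi-\beta\hat w:\alpha,\beta\in[1,2]\}$.
These sets have volume at least $r$ and lie in a ball of radius $5$.
So it suffices to show that each meets $O(1)$ others.

Suppose two of them meet.
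Since $r^{10}>2\eta$, (F3) gives outcomes $\omega,\omega'$ with these two labels such that $\ip{\hat\xi}{\hat w'}$ and $\ip{\hat\xi'}{\hat w}$ are both at least $-r^2$.
For suitable $\alpha,\alpha',\beta,\beta'\in[1,2]$, the vectors $D_1:=\alpha\hat\xi-\alpha'\hat\xi'$ and $D_2:=\beta\hat w-\beta'\hat w'$ satisfy $|D_1-D_2|=O(r)$.
Expanding the inner product gives $\ip{D_1}{D_2}\le16r^2$.
Hence
$$|D_1|^2+|D_2|^2=|D_1-D_2|^2+2\ip{D_1}{D_2}\le O(r^2).$$
So the two labels are within distance $O(r)$, as required.

We now compare two classes.
Let $h:=\HH(A_1\mid\mathcal V)$.
\begin{itemize}
\item Take $C=A_1$ on $\mathcal V$.
Within one value, $|\hat\xi-\hat\xi'|=O(r)$, so $C$ has order $1$.
Since $A_1$ is a function of $x$, \eqref{eq:order} gives $\cost(C)\le\rho(h-\Gamma)+O(1)$.
\item Take $C=(A_1,A_2)$ on $\mathcal V$.
Within one value,
$$\ip{\hat\xi'}{\hat w}+\ip{\hat\xi}{\hat w'}=\ip{\hat\xi}{\hat w}+\ip{\hat\xi'}{\hat w'}-\ip{\hat\xi-\hat\xi'}{\hat w-\hat w'}=O(r^2).$$
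By (F3), both terms on the left are at least $-r^2$, except with conditional probability $2r^2$.
So $C$ has order $2$.
The count of heavy labels gives $\HH(C)\le\rho\Gamma+O(1)$ and $\HH(C\mid x)\le\rho(\Gamma-h)+O(1)$.
Hence $\cost(C)\le-\rho h+O(1)$.
\end{itemize}
Both classes have $O(1/r)\le r^{-2}$ values.
Their costs sum to at most $-\Gamma/4+O(1)$, so one of them works.
\end{proof}

This completes the definition of the process.
If $Y_{j_k}$ is flat, we use the class from Lemma \ref{lem:gain}.
Otherwise we set $C_k=\bot$, at cost at most $1$.

\subsection{Many Cells Are Flat}

In this subsection, probabilities include a uniformly random choice of the level $j\in\{1,\dots,J\}$, unless $j$ is fixed explicitly.
The round of $j$ is $k$.

A \emph{decoupled source} is a source $y\sim\nu_k$ drawn independently of everything else given $W_k$.
Expectations over $y$ are what the norm $\|\cdot\|$ measures.
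If a variable $Z$ determines $W_k$, then $(x,Z)$ has relative entropy $\II(x;Z\mid W_k)$ with respect to $(y,Z)$.
Likewise, by Lemma \ref{lem:budget},
\begin{equation}\label{eq:couple}
(j,x',\omega,Y_j)\text{ has relative entropy at most $B$ with respect to }(j,y,\omega,Y_j).
\end{equation}
So by \eqref{eq:rare}, events that are rare enough for $y$ are also rare for $x'$.
This does not apply to $x$ itself, which is strongly correlated with $p$.
The next lemma deals with $x$.

\begin{lemma}[The Own Offset Is Near the Center]\label{lem:own}
Let $\Delta_j:=|\phi_x(p)-c_j(x)|/(a_k(x)T_j)$.
For every integer $2\le d\le N$,
$$\Pr[\Delta_j\ge2^d]\le\frac{5+3B}{d-1}+\frac{2B}{N}+o(1).$$
\end{lemma}
\begin{proof}
Fix $j\le J-d$, and let $k'\in\{k,k+1\}$ be the round of $j+d$.
Put
$$\chi_j:=\frac{|c_{j+d}(x)-c_j(x)|}{a_k(x)T_j},\qquad\alpha_j:=\frac{a_{k'}(x)}{a_k(x)},\qquad\zeta_j:=\log(1+\chi_j)+\log(1+\alpha_j).$$
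With a decoupled source in place of $x$, the mean of $\alpha_j$ is at most $2$.
The mean of $\chi_j$ is then at most $h_j$, by Lemma \ref{lem:small} and Jensen's inequality.
So \eqref{eq:dv} gives $\E\zeta_j\le\log(1+h_j)+2+2\beta_k+\beta_{k+1}$, where $\beta_K:=0$.
By Lemma \ref{lem:budget}, $\sum_j\E\zeta_j\le(5+3B)J$.

The triangle inequality gives $\Delta_j\le\chi_j+2^{-d}\alpha_j\Delta_{j+d}$, and therefore
$$\log(1+\Delta_j)\le\zeta_j+\log(1+\Delta_{j+d})-(d-1)\,\one[\Delta_{j+d}\ge2^d].$$
Sum this over $j\le J-d$.
The logarithms telescope, leaving on the right only those of the last $d$ levels.
By \eqref{eq:dv} and Lemma \ref{lem:small}, each of those has mean at most $i_k+\log(1+h_j)\le BK+o(J)$.
Dividing by $(d-1)J$ proves the lemma.
\end{proof}

Next we show that offsets usually grow linearly along a piece.
Let the \emph{velocity} $v_j(y,\omega)$ be the average of $g_y/a(y)$ over $P_j$.
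Given $R\ge1$ and an integer $q$, put $j_0:=j-q^2$ and $t_0:=\min P_{j_0}-1$.
Call the pair $(y,\omega)$ \emph{straight} if $j_0$ is a level of round $k$ and:
\begin{itemize}
\item[(S1)] $v_j\le R$ and $|v_j-v_{j_0}|\le2^{-q}$,
\item[(S2)] $|c_j(y)-\phi_y(p_{t_0})-a(y)\,v_{j_0}\cdot(t-t_0)|\le4R\,a(y)T_j$,
\item[(S3)] $|P_{j_0}|\ge T_{j_0}/R$.
\end{itemize}

\begin{lemma}[Straightness]\label{lem:straight}
For each $\gamma>0$ there is $R=R(\gamma,B)$ such that, for every $q$ and all sufficiently large $N$, each of $(x,\omega)$ and $(x',\omega)$ is straight with probability at least $1-\gamma$.
\end{lemma}
\begin{proof}
The level $j_0$ falls outside the round with probability at most $q^2/N$, and we discard this case.
By Lemma \ref{lem:long}, (S3) fails with probability at most $15/R$.
For $(x,\omega)$ all velocities are zero, and (S2) follows from Lemma \ref{lem:own}.

For $(x',\omega)$, by \eqref{eq:couple} it suffices to make the failure probability arbitrarily small for a decoupled $y$.
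By Markov's inequality and Lemma \ref{lem:small}, with probability $1-O(1/R)$ we have $v_j,v_{j_0}\le R$ and $|c_j(y)-\phi_y(p)|\le R\,a(y)T_j$.

Within a round, $v_j$ is a martingale of mean at most $1$ with respect to $\mathcal F_j:=(y,\Lambda,Y_j,P_j)$.
So $\E\sqrt{v_j}$ is nonincreasing and lies in $[0,1]$.
By telescoping, the nonnegative variable $\sigma:=\sqrt{v_{j_0}}-\E[\sqrt{v_j}\mid\mathcal F_{j_0}]$ has mean at most $q^2/N$ over the retained levels.
Put $D:=\E[\,|v_j-v_{j_0}|\mid\mathcal F_{j_0}]$.
By Cauchy--Schwarz,
$$D^2\le\E\big[(\sqrt{v_j}-\sqrt{v_{j_0}})^2\mid\mathcal F_{j_0}\big]\cdot\E\big[(\sqrt{v_j}+\sqrt{v_{j_0}})^2\mid\mathcal F_{j_0}\big]\le2\sigma\sqrt{v_{j_0}}\cdot4v_{j_0}.$$
So as $N$ grows, both $D\le2^{-q^2}$ and $|v_j-v_{j_0}|\le2^{-q}$ hold with probability tending to $1$.

Now sum $g_y/a(y)-v_{j_0}$ over the positions $t_0+1,\dots,t$.
The level-$j$ pieces before $P_j$ contribute at most $|P_{j_0}|D\le T_j$ in absolute value.
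The positions in $P_j$ contribute at most $RT_j$.
This gives (S2).
\end{proof}

The next lemma is where we use that there are only about $L^3$ points.

\begin{lemma}[Rank Four Forces Growth]\label{lem:rank}
Fix an integer $m$ and $\theta>0$.
Let $\omega_1,\dots,\omega_m$ be conditionally independent copies of $\omega$ given $Y_j$, with sources $x_1,\dots,x_m$.
If $N$ is sufficiently large, then with probability at least $0.2$, every $4\times4$ minor of the matrix $(M(x_e,\omega_b))_{e,b\le m}$ has absolute value less than $\theta^4$.
\end{lemma}
\begin{proof}
Take $R$ from Lemma \ref{lem:straight} with $\gamma=1/(100m^2)$, and let $q$ be large.
Hidden constants in this proof depend on $m,\theta,R,B$, but not on $q$ or $N$.
Let $\mathcal E$ be the event that all pairs $(x_e,\omega_b)$ are straight and some $4\times4$ minor has absolute value at least $\theta^4$.
It suffices to show that $\Pr[\mathcal E]\le0.79$.
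Fix a level $j$ for which $j_0$ is in the same round.

On $\mathcal E$, pick such a minor.
Since $\hat a\ge a$, the same minor of the velocity matrix $(v_j(x_e,\omega_b))$ is at least as large.
Round its entries to multiples of $2^{-q}$ to get a $4\times 4$ matrix $A$.
By (S1), the entries of $A^{-1}$ are $O(1)$.
Let $\kappa$ record $A$ and the chosen rows and columns, with $\kappa=\bot$ outside $\mathcal E$.
Then $\HH(\kappa)=O(q)$.
Put $Z:=(Y_{j_0},x_1,\dots,x_m,\kappa)$.

\emph{Positions stay spread out given $Z$.}
Write $\omega_b=(\Lambda_b,t_b)$, let $P^b$ be its level-$j_0$ piece, and let $\Pi_b:=(\Lambda_b,P^b)$.
For each value $\zeta$ of $Z$ define
$$D_b(\zeta):=\E[\log|P^b|\mid Z=\zeta]-\HH(t_b\mid\Pi_b,Z=\zeta)\ge0.$$
The source $x_b$ is determined by $\Lambda_b$.
The other sources are independent of each other and of $\omega_b$ given $Y_j$.
Thus
$$\E D_b(Z)=\II(t_b;Z\mid\Pi_b,Y_{j_0})\le m\,\II(x;Y_j\mid W_k)+\HH(\kappa)\le m\beta_k+O(q).$$

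\emph{Four independent directions.}
Condition on a value $\zeta$ of $Z$ with $\kappa\ne\bot$.
Let $y_1,\dots,y_4$ be the sources of the chosen rows, and renumber so that the chosen columns are $1,\dots,4$.
Define
$$X:=A^{-1}\left(\frac{c_j(y_e)}{a(y_e)T_j}\right)_{e\le4}\in\mathbb R^4,$$
which is a function of $Y_j$.
Let $\mathbf e_b$ be the $b$th unit vector.
By (S1) and (S2), for each $b\le4$ we have
\begin{equation}\label{eq:line}
X=X_0(\Pi_b)+\big(\mathbf e_b+\mathbf d(\Pi_b)\big)\,t_b/T_j+O(1),\qquad|\mathbf d(\Pi_b)|=O(2^{-q}),
\end{equation}
where the vectors $X_0$ and $\mathbf d$ are determined by $\Pi_b$.

Let $X^l:=\lfloor X/2^{ql}\rfloor$ coordinatewise, for $0\le l\le q$.
By \eqref{eq:line}, fixing $\Pi_b$ and the coordinate $X_b^{l+1}$ confines $t_b/T_j$ to a range of length $O(2^{q(l+1)})$.
The other three coordinates $X^l_{-b}$ of $X^l$ then have $O(1)$ possible values.
So the chain rule gives
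$$\HH(X^l\mid X^{l+1})\ge\sum_{b=1}^4\HH(X_b^l\mid X^l_{-b},X_b^{l+1},\Pi_b)\ge\sum_{b=1}^4\HH(X_b^l\mid X_b^{l+1},\Pi_b)-O(1).$$
Summing over $l<q$,
$$\HH(X^0)\ge\sum_{b=1}^4\big(\HH(X_b^0\mid\Pi_b)-\HH(X_b^q\mid\Pi_b)\big)-O(q).$$
Since $|P^b|\le2^{q^2}T_j$, we have $\HH(X_b^q\mid\Pi_b)=O(1)$.
Given $\Pi_b$ and $X_b^0$, there are $O(T_j)$ possible values of $t_b$.
So (S3) gives $\HH(X_b^0\mid\Pi_b)\ge q^2-D_b(\zeta)-O(1)$.

Averaging over $\zeta$, we conclude that for this level
$$h_{j_0+1}+\dots+h_j=\HH(Y_j\mid Y_{j_0})\ge\HH(Y_j\mid Z)\ge4q^2\Pr[\mathcal E\mid j]-m^2\beta_k-O(q).$$
Now average over $j$ and apply Lemma \ref{lem:budget}.
We get $3.1q^2\ge4q^2\Pr[\mathcal E]-O(q)$, so $\Pr[\mathcal E]\le0.79$ for large $q$.
\end{proof}

Lemma \ref{lem:rank} controls typical entries, whereas (F4) is a bound on a mean.
The purpose of cores is to limit the contribution of rare large entries.
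Put $V:=2^{2s^2}$.

\begin{lemma}[Cores]\label{lem:core}
For each $\gamma>0$, if $s$ is sufficiently large in terms of $\gamma$ and $B$, and $N$ is sufficiently large, then
$\Pr[t\text{ is not in the core}]\le\gamma$ and $\E(M^\circ(x',\omega)-V)_+\le\gamma$.
\end{lemma}
\begin{proof}
The level $j+s$ is outside the round with probability $s/N$.
Apart from this case, Markov's inequality and Lemmas \ref{lem:small} and \ref{lem:budget} show that $t$ violates the two conditions of regularity with probabilities $O(2^{-s/2})$ and $O(1/s)$.
The core is nonempty if at most a quarter of $P_j$ is irregular and $|P_j|\ge2^{1-s/4}T_j$.
By Markov's inequality and Lemma \ref{lem:long}, this fails with probability $O(1/s)$.
A position outside a nonempty core is irregular or equals $t^-$, and $\Pr[t=t^-]=o(1)$.
This proves the first bound.

For the second, let $y$ be decoupled and put $\sigma(y):=\E[\,|\phi_y(p)-c_j(y)|\mid Y_j]$.
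By Lemma \ref{lem:small}, $\sigma(y)\le2^sa(y)T_j$ with probability $1-O(2^{-s})$.
Let $c^\pm$ be the centers of the level-$(j+s)$ cells at the regular positions $t^\pm$.
These cells have conditional probability at least $2^{-s^2}$, so $|c^\pm(y)-c_j(y)|\le2^{s^2}\sigma(y)$.
The increments over the core sum to $\phi_y(p_{t^+})-\phi_y(p_{t^-})$.
Hence whenever $\sigma(y)\le2^sa(y)T_j$ and $t$ is in the core,
$$(M^\circ(y,\omega)-V)_+\le2^{s/4}\sum_\pm\frac{|\phi_y(p_{t^\pm})-c^\pm(y)|}{a(y)T_j}.$$
By regularity, the right side has mean at most $2^{1-s/4}$ over $y$.
The function $\psi(y):=\E[(M^\circ(y,\omega)-V)_+\mid Y_j]$ takes values in $[0,1]$, so $\E\psi(y)=O(2^{-s/4})$.
By \eqref{eq:couple} and \eqref{eq:rare}, $\E\psi(x')$ also tends to $0$ as $s$ grows.
\end{proof}

\begin{lemma}\label{lem:flat}
The cell $Y_j$ is flat with probability at least $0.1$.
\end{lemma}
\begin{proof}
Choose $s$ by Lemma \ref{lem:core} with $\gamma=\eta/100$.
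By Markov's inequality, with probability at least $0.95$ the cell satisfies (F1) and
\begin{equation}\label{eq:tail}
\E[(M^\circ(x',\omega)-V)_+\mid Y_j]\le\eta/2.
\end{equation}

Let $\theta:=\eta/(4V)$ and $m:=\lceil320/\theta\rceil$, and sample the matrix of Lemma \ref{lem:rank}.
Give each $d\times d$ submatrix with $0\le d\le4$ the \emph{score} $|\det|/\theta^d$, where the empty submatrix has score $1$.
Then enlarge the matrix using two more samples $\omega,\omega'$.
A uniformly random submatrix of maximum score uses at most $8$ of the $m+2$ exchangeable samples.
So the maximum score increases with probability at most $16/m\le0.05\,\theta$.

By Lemma \ref{lem:rank} and Markov's inequality, with probability at least $0.15$ the cell admits a choice of $\omega_1,\dots,\omega_m$ with two properties:
the maximum score is attained by a $d\times d$ submatrix $A$ with $d\le3$, and two more samples increase it with probability at most $\theta$.
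Fix this choice.
Let $\xi(y)$ be the row of $y$, restricted to the columns of $A$ and multiplied on the right by $A^{-1}$.
Let $w(\omega)$ be the column of $\omega$, restricted to the rows of $A$.
Pad both to length $3$ with zeros.
Each entry of $w$ is nonnegative with mean at most $1$, so $\E|w|\le3$.

Suppose $\omega,\omega'$ do not increase the maximum score, and let $y\in\{x,x'\}$.
By Cramer's rule, each entry of $\xi(y)$ has absolute value at most $1$.
So we may reset $\xi$ to $0$ wherever $|\xi|>2$ without affecting this case.
Bordering $A$ with row $y$ and column $\omega$ multiplies its determinant by $M(y,\omega)-\ip{\xi(y)}{w(\omega)}$.
Therefore
$$|M(y,\omega)-\ip{\xi(y)}{w(\omega)}|\le\theta.$$
Since $M(x,\omega)=0$ and $M\ge0$, this gives (F2) and (F3).
If \eqref{eq:tail} also holds, then $M^\circ\le2M$ bounds the left side of (F4) by $2\theta+V\theta+\eta/2\le\eta$.
So the cell is flat with probability at least $0.15-0.05$.
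\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:popular}]
Whether $Y_j$ is flat does not depend on the independent choice of $j_k$.
So by Lemma \ref{lem:flat}, the expected number of rounds in which $Y_{j_k}$ is flat is at least $K/10$.
Lemmas \ref{lem:step} and \ref{lem:gain} give
$$\Phi_K\le\Phi_0+K\big(O(1)-\Gamma/80\big)$$
with an absolute hidden constant.
Choose $r$ so that the right side is at most $\Phi_0-K$, and then choose $s$ and $N$ as required above.
By Lemma \ref{lem:pigeon},
$$K\le1+11\eps\log L=1+0.55(\log L)/N.$$
For large $L$ this contradicts the definition of $K$, so \eqref{eq:hard} is false.
\end{proof}

\section{Exact Hopsets}

We now prove Theorem \ref{thm:hopset} with $\delta:=\eps/10$.
We may assume that $n$ is large.
We may also assume that $G$ is directed: an undirected graph can be bidirected, and the orientations of the hopset edges forgotten at the end.
Let $L$ be the power of two with $n^{1/2-\delta}\le L<2n^{1/2-\delta}$.
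Then
\begin{equation}\label{eq:params}
L^{1+\eps}\ge n^{1/2+3\delta},\qquad L^{2+\eps}\ge n,\qquad L^{1-\eps}\le2n^{1/2-5\delta}.
\end{equation}
A reachable pair $(u,v)$ is \emph{thin} if $|\Int(u,v)|\le n^{1/2+2\delta}$.
Its \emph{hop distance} is the least number of edges on a shortest $u\leadsto v$ path in $G\cup H$.
Hopset edges change neither distances nor intervals.

\subsection{Initialization Phase}

The first phase is folklore sampling, applied to intervals instead of paths.

\begin{mdframed}
\textbf{(Initialization Phase)}
Choose a set $S$ of at most $\lceil n^{1/2-\delta}\rceil$ nodes that meets $\Int(u,v)\setminus\{u,v\}$ for every reachable pair $(u,v)$ that is not thin.
Let $H$ contain an edge for every reachable pair in $S\times S$.
\end{mdframed}

A random set of this size misses any one of these intervals with probability $\exp(-\Omega(n^\delta))$.
So $S$ exists, and this phase adds $O(n^{1-2\delta})$ edges.

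\begin{lemma}[Hopset Correctness]\label{lem:correct}
If every thin pair has hop distance less than $2L$, then $H$ has hopbound at most $4L$.
\end{lemma}
\begin{proof}
Let $(u,v)$ be a reachable pair that is not thin.
Let $u'$ be a node of $S\cap\Int(u,v)$ minimizing $\dist(u,u')$.
Let $v'$ be a node of $S\cap\Int(u',v)$ minimizing $\dist(v',v)$.
Neither $\Int(u,u')\setminus\{u'\}$ nor $\Int(v',v)\setminus\{v'\}$ meets $S$, so both $(u,u')$ and $(v',v)$ are thin.
Joining their paths, with the edge $(u',v')$ if $u'\ne v'$, gives a shortest $u\leadsto v$ path with at most $4L$ edges.
\end{proof}

\subsection{Completion Phase}

The second phase is the greedy algorithm of \cite{BRR10,BBB25}, restricted to thin pairs.
Call a thin pair \emph{active} if its hop distance is at least $2L$.
Let $\Psi$ be the sum of the hop distances of the active pairs.

\begin{mdframed}
\textbf{(Completion Phase)}
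While $\Psi>0$, add to $H$ the edge $(u,v)$, of weight $\dist(u,v)$, that decreases $\Psi$ the most.
\end{mdframed}

\begin{lemma}[Completion Edge Bound]\label{lem:complete}
The completion phase adds $O(n^{1-3\delta}\log n)$ edges.
\end{lemma}
\begin{proof}
Suppose there are $A$ active pairs, so that $\Psi\le An^{1/2+2\delta}$.
For each of them, fix a shortest path in $G\cup H$ with the fewest edges.
By averaging, some set of at most $\lceil n/L\rceil$ nodes meets the first $L$ nodes of at least $A/2$ of these paths.
From each such path, take a subpath of $L$ edges that starts at one of those meeting nodes.
Let $\pi$ be uniform in the resulting multiset.

The endpoints of $\pi$ form a thin pair, and their distance is at most $n^{1/2+2\delta}\cdot n^\delta$.
By \eqref{eq:params}, Theorem \ref{thm:popular} applies to $\pi$ in the graph $G\cup H$.
It gives an edge whose addition decreases $\Psi$ by at least
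$$\frac A2\cdot L^{-1+\eps}\ge\frac{\Psi}{4n^{1-3\delta}}.$$
Since $\Psi$ is an integer and is initially at most $n^3$, the bound follows.
\end{proof}

By Lemmas \ref{lem:correct} and \ref{lem:complete}, the final set $H$ has $O(n^{1-2\delta})$ edges and hopbound $O(n^{1/2-\delta})$.
This proves Theorem \ref{thm:hopset}.
Both phases run in polynomial time, since $S$ can be found by the greedy hitting set algorithm and the refinement process is used only in the analysis.

\end{document}
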